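\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}\newcommand{\cR}{\mathcal R}\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}\newcommand{\ii}{\mathrm i}
\newcommand{\Hom}{\operatorname{Hom}^{\bullet}}\newcommand{\Tot}{\operatorname{Tot}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

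\title{The DK Conjecture for Simple Flips of Homogeneous Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every generalized Grassmannian flip induces an embedding of derived categories, as conjectured by Leung and Xie. The result holds for any simple flip of smooth projective varieties whose exceptional divisor is fibred in homogeneous varieties of Picard number two, and the orthogonal complement is determined. The mutations are governed by the Toda lattice. We verify their consistency in rank one and obtain the general case from a Bochner tube theorem.
\end{abstract}

\maketitle

\section{Introduction}

The DK flip conjecture of Bondal--Orlov \cite{BO} and Kawamata \cite{Ka} predicts that a flip $Y_\alpha\dashrightarrow Y_\beta$ of smooth projective varieties gives an embedding $D(Y_\beta)\hookrightarrow D(Y_\alpha)$. Beyond the toroidal case, the first test is the class of \emph{simple} flips, which are resolved by one smooth blowing-up on each side. Following Kanemitsu's work on flops \cite{Kan}, Leung and Xie \cite{LX} classified those of homogeneous type (Table \ref{tab}) and conjectured the embedding for all of them \cite[\S2.5]{LX}. The cases in the literature are the standard flips \cite{BO}, the flips given by $\mathrm{Fl}(1,2;n)$ \cite{LX0,Ra} together with their symplectic analogues, and the ninefold given by $\mathrm{IFl}(2,3;6)$ \cite{LX}. We prove the whole conjecture, with no assumption on the neighbourhood of the exceptional locus.

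\begin{theorem}\label{main}
Let $Y_\alpha\leftarrow X\rightarrow Y_\beta$ be blowings-up of smooth projective varieties along smooth connected centres of codimensions $2\le r_\alpha\le r_\beta$, with the same exceptional divisor $E$. Assume that there is a smooth morphism $E\to B$ whose fibres are isomorphic to a rational homogeneous variety $R$ of Picard number two, and that the two projections of $E$ induce the two contractions of $R$. Then
\[
D(Y_\alpha)=\langle D(B,\mathfrak a_1),\dots,D(B,\mathfrak a_n),\,D(Y_\beta)\rangle,\qquad n=\chi(R)\Bigl(\frac1{r_\alpha}-\frac1{r_\beta}\Bigr),
\]
for some Brauer classes $\mathfrak a_i$ on $B$.
\end{theorem}

\begin{table}[ht]
\begin{tabular}{|c|c|c|}
\hline
Type & $R$ & $\{r_\alpha,r_\beta\}$\\ \hline
$A_m\times A_n$ & $\PP^m\times\PP^n$ & $\{m+1,\ n+1\}$\\
$A_n$ & $\mathrm{Fl}(k,k+1;n+1)$ & $\{k+1,\ n+1-k\}$\\
$B_n$ & $\mathrm{OFl}(n-1,n;2n+1)$ & $\{2,\ n\}$\\
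$B_3$ & $\mathrm{OFl}(1,3;7)$ & $\{3,\ 4\}$\\
$C_n$ & $\mathrm{IFl}(k,k+1;2n)$ & $\{k+1,\ 2n-2k\}$\\ \hline
\end{tabular}
\medskip
\caption{The fibres that give flips (when $r_\alpha\ne r_\beta$)}\label{tab}
\end{table}

We also obtain the embedding predicted by Fatighenti, Kapustka, Mongardi and Rampazzo \cite{FKMR}, who proved it for $\mathrm{Fl}(1,2;n)$.

\begin{corollary}\label{zero}
Let $p_\gamma:R\to Z_\gamma$ $(\gamma=\alpha,\beta)$ be the two projective bundles, and let $s\in H^0(R,\cO(1,1))$. If the zero loci $V_\gamma\subset Z_\gamma$ of $p_{\gamma*}s$ have the expected codimensions $r_\alpha\le r_\beta$, then $D(V_\beta)$ embeds in $D(V_\alpha)$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item Our concern is with flips, but the proof also allows $r_\alpha=r_\beta$. For simple flops see Rampazzo--Zhang \cite{RZ}, who prove the equivalence up to dimension fifteen and also reduce it to mutations on one fibre.
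\item The guiding idea is Dubrovin's \cite{Du}, as developed in \cite{GGI,HL}: exceptional collections should mutate along with the spectrum of quantum cohomology. For flag varieties this spectrum is given by the Toda lattice \cite{Kim}. The proof itself uses no Gromov--Witten theory. The lifts in Lemma \ref{lift} are categorical analogues of stable envelopes \cite{MO}. The passage from rank one to higher rank imitates the use of Bochner's theorem in the continuation of Eisenstein series.
\end{enumerate}
\end{remark}

The proof has four stages. First, we attach an orbifold $\cX$ and a branched cover of an affine space to the flip. Second, over a few convex tubes in that space we build periodic exceptional collections on $\cX$, indexed by the sheets, from Landau--Ginzburg models in one variable. The convex hull of these tubes is the whole space, so the collections extend everywhere. Third, a scaling limit turns them into ordinary exceptional collections whose monodromy is given by line bundles. Finally, near two boundary points this monodromy forces Orlov's two decompositions to appear, and a path between the two points supplies the mutations.

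Section 2 sets up the geometry, Section 3 constructs the mutations, and Section 4 proves Theorem \ref{main} and Corollary \ref{zero}.

\subsection*{Conventions}
We work over $\CC$. We write $D(S)$ for the bounded derived category of coherent sheaves and SOD for semiorthogonal decomposition. Exceptional objects are taken up to shift. We use the following standard facts.
\begin{itemize}
\item An SOD stable under the pullback of an ample line bundle on a base is linear over the base. It then restricts to open subsets of the base, and to fibres if the morphism is flat \cite{Ku}.
\item An admissible subcategory of a homologically smooth category is homologically smooth \cite{LS}.
\item Exceptional objects are invariant under connected groups.
\end{itemize}

\section{Generalized Grassmannian Flips}

\subsection{The local model}
Let $G$ be the universal cover of $\operatorname{Aut}^0R$, with simple roots $\alpha_j$ and fundamental weights $\omega_j$ $(j\in I)$. Put $\rho=\sum\omega_j$. Let $F$ be the full flag variety, with line bundles $L_\lambda$ that are nef for dominant $\lambda$. The variety $R$ is given by two nodes $\alpha,\beta\in I$, and $p_\gamma:R\to Z_\gamma$ is a $\PP^{r_\gamma-1}$-bundle over the generalized Grassmannian of the node $\gamma$. Put
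\[
J=I\setminus\{\alpha,\beta\},\qquad H=\omega_\alpha+\omega_\beta=\textstyle\sum d_j\omega_j .
\]
The local model $X^\circ=\Tot_R(L_H^{-1})$ is the blowing-up of the zero section of a vector bundle $X^\circ_\gamma\to Z_\gamma$. Since $K_R=-r_\beta\omega_\alpha-r_\alpha\omega_\beta$, the canonical class
\begin{equation}\label{K}
K_{X_\beta^\circ}=(r_\beta-r_\alpha)\,\omega_\beta
\end{equation}
is globally generated. Let $\cD_\gamma$ be the pushforward of $p_\gamma^*D(Z_\gamma)$ from the zero section $R\subset X^\circ$. Orlov's formula \cite{Or} reads
\[
D(X^\circ)=\langle\cJ_\gamma,D(X^\circ_\gamma)\rangle,\qquad \cJ_\gamma=\langle\cD_\gamma((r_\gamma-1)R),\dots,\cD_\gamma(R)\rangle .
\]
We also write $\cJ_\gamma$ for any twist of it by a power of $\cO(R)$.

A \emph{move} on an exceptional collection with proper support is a mutation of neighbours, or the rotation $(A_1,\dots,A_n)\leftrightarrow(A_n\otimes K,A_1,\dots,A_{n-1})$. Moves preserve the orthogonal complement up to equivalence. The core of the paper is the following statement.

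\begin{theorem}\label{local}
There is an exceptional collection refining the decomposition of $\cJ_\beta$ which can be carried by moves to a collection with an initial segment generating $\cJ_\alpha$.
\end{theorem}

\subsection{An auxiliary orbifold}
Let $\Gm$ act on $F$ by a regular cocharacter of the maximal torus. For a fixed point $y$, define $p_y\in\mathfrak t$ by letting $\langle\lambda,p_y\rangle$ be the weight of $L_\lambda$ at $y$. The $p_y$ form a regular Weyl orbit. Let $S_y$ be the Schubert cell tangent to the positive weights at $y$, and write $y<y'$ if $S_y$ lies in the boundary of $S_{y'}$. In that case the integers $\langle\omega_j,p_{y'}-p_y\rangle$ are nonnegative and not all zero. Fix an integer $m$ with $m_y:=m-\langle H,p_y\rangle>0$ for all $y$. Write $\rho=\sum a_i\alpha_i$, and choose $N\ge2$ so large that
\begin{equation}\label{kappa}
\kappa:=\frac{4\max m_y}{N-1}\quad\text{satisfies}\quad 3\kappa\sum a_i<1 .
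\end{equation}

Compactify $\Tot_F(L_H^{-1})$ to a $\PP^1$-bundle and take $N$-th roots of its zero and infinity sections. Call the resulting stack $\cX$ and its root divisors $D_0,D_\infty$, and put $\cX^\circ=\cX\setminus D_\infty$. Let $\Gm$ act on $\cX$ by the cocharacter combined with fibrewise scaling of weight $m$. Writing $(n)$ for the twist by a character, we have $\cO(ND_0-ND_\infty)=L_H^{-1}(m)$.

\subsection{The spectral cover}
For $p\in\mathfrak t$ and $q\in\CC^I$, put $p_j=\langle\omega_j,p\rangle$ and $p_H=\langle H,p\rangle$. Using an invariant form, consider the Lax matrix $p+\sum(f_j+q_je_j)$ in the Langlands dual Lie algebra. Normalize $e_i$ so that the quadratic invariant of the $i$-th $\mathfrak{sl}_2$ is $\langle\alpha_i,p\rangle^2/4-q_i$. By Kostant \cite[\S2]{Ko}, the level sets of the invariant polynomials in $\mathfrak t\times(\CC^*)^I$ are smooth and Lagrangian for $\sum dp_j\wedge d\log q_j$.

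Given parameters $Q\in\CC^I$, $c\in\CC^*$ and $c'\in\CC$, consider the equations
\begin{equation}\label{bethe}
q_j=Q_jx^{d_j},\qquad x+Ncx^N-N\xi=m-p_H,\qquad x^N\xi=c',
\end{equation}
where the Lax matrix is required to have the same invariants as the $p_y$. We call this system \emph{massive}. In the \emph{massless} system, $m=0$ and the Lax matrix is nilpotent. For bounded parameters $|p|=O(1+|x|^{1/2})$, so the solutions are locally bounded. Hence both systems are finite flat covers of the parameter space. Setting $Q=0$ shows that the degree is $2N\chi(F)$.

Put $Q_j=e^{-t_j}$, $c=e^{-\tau}$, $c'=e^{-\tau'}$, and let $V=\CC^I\times\CC^2$ be the space of all $\sigma=(t,\tau,\tau')$. We identify $t$ with $\sum t_j\omega_j$. A lattice vector $\lambda=(\lambda_0,i,j)\in V$ gives a line bundle $L_\lambda=L_{\lambda_0}(iD_0+jD_\infty)$. Set $x=e^u$ and
\[
g(u)=-e^u-ce^{Nu}-c'e^{-Nu}+mu .
\]
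On the cover, the form
\[
\theta=\textstyle\sum p_j\,dt_j+cx^Nd\tau+\xi\,d\tau'=dg-\sum p_j\,d\log q_j
\]
is closed.

The massless system is homogeneous if $p,x,\xi$ have weight $1$ and $Q_j,c,c'$ have weights $2-d_j$, $1-N$, $1+N$. Write $a\cdot\sigma$ for this scaling, with a chosen branch of $\log a$. The contraction of $\theta$ with the Euler field is
\[
z=-\textstyle\sum(2-d_j)p_j+(N-1)cx^N-(N+1)\xi .
\]
In the massless system $\theta=dz$, and we call the values of $z$ the \emph{spectrum}.

For $K\subset I$, a \emph{$K$-point} is a parameter with $c'=0$ at which $Q_j=0$ exactly for $j\notin K$. Its \emph{top solutions} are the massless solutions with $\xi=0$, formed for the Levi subalgebra with nodes $K$ and counted with their multiplicities there.

\begin{lemma}\label{spec}
\begin{enumerate}
\item For general $\sigma\in V$, the spectrum consists of $2N\chi(F)$ distinct points.
\item At a general $I$-point, the solutions with $x\ne0$ give simple points of the spectrum. The values $z_*$ of the solutions with $x=0$ depend only on $(Q_j)_{j\in J}$. At a general $J$-point, each $z_*$ comes from exactly one top solution.
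\item Let $\{\gamma,\gamma'\}=\{\alpha,\beta\}$, $K=J\cup\{\gamma'\}$ and $r=r_\gamma$. As $Q_{\gamma'}\to0$, exactly $r$ top solutions tend to a given $z_*$. One has $x=0$. The others have $x\neq0$ and $z-z_*\sim bQ_{\gamma'}^{1/(r-1)}$, with $b\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Kostant's theorem the solutions with $x\ne0$ form a smooth variety, both over $V$ and over the set of $I$-points. So they are generically simple. The form $dz=\theta$ determines a solution, so distinct sheets have distinct functions $z$. If $x=0$, then $q_\alpha=q_\beta=0$, and we are left with the Toda system of $J$, to which the same argument applies. This proves (1) and (2).

For (3), put $p=p_{\gamma'}$ and $q=q_{\gamma'}$. Near a simple solution for $J$, the Toda system of $K$ is an $r$-sheeted cover of the $q$-disc. We claim that $p^r\sim b'q$ with $b'\ne0$. Since $p_\gamma$ is a projective bundle, $\gamma'$ is the first node of a component of $K$ of type $A_{r-1}$ or $C_{r/2}$. The Lax matrix of this component is tridiagonal, of size $r$ or $r+1$ respectively. After rescaling $p$ and $q$, its characteristic polynomial gives
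\begin{align*}
T^r&=(T-p)P_0(T)-qP_1(T),\quad\text{or}\\
T^{r+1}&=(T^2-p^2)P_0(T)-q\bigl((T+p)P_1(T)+(T-p)P_1(-T)\bigr)+q^2P_2(T).
\end{align*}
Here $P_0$ and $P_1$ are consecutive minors of a tridiagonal matrix with nonzero off-diagonal entries, so they are coprime. At $q=0$ the polynomial $P_0$ is a power of $T$, and therefore $P_1(0)\ne0$. In the second formula $P_0$ and $P_2$ are odd, and we divide by $T$. Setting $T=p$ now proves the claim.

Thus $p$ is a local coordinate. Since $x\sim-p$, the equation $q=Q_{\gamma'}x$ has the root $p=0$ and $r-1$ roots with $p^{r-1}\sim-b'Q_{\gamma'}$. Finally, $dz=-p\,d\log Q_{\gamma'}$.
\end{proof}

\section{Computation of Mutations}

\subsection{Markings}
Let $\cT$ be the $\Gm$-equivariant derived category of a smooth proper Deligne--Mumford stack, or a subquotient of it. Subcategories are assumed thick and stable under $(1)$.

A \emph{configuration} is a finite union of cosets of $2\pi\ii\ZZ$ in $\CC$, and $\Im w$ is the \emph{height} of $w$. When the heights are distinct, a \emph{marking} is a full exceptional collection $(A_w)$ in $\cT$, indexed by the configuration, such that
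\[
A_{w+2\pi\ii}=A_w(1),\qquad \Hom(A_w,A_{w'})=0\ \text{ if }\Im w>\Im w'.
\]
When two heights cross, we mutate the object of the right-hand point through the object of the left-hand point, periodically. By the braid relations for mutations, this makes the markings a covering space of the space of configurations. So we may speak of continuous families of markings.

A subcategory is \emph{spanned} if it is generated by some of the $A_w$. The subcategory spanned by the points to the left of a vertical line stays constant as long as no point meets that line.

\begin{lemma}\label{lift}
Assume that all heights are distinct.
\begin{enumerate}
\item A marking of $\cT$ induces markings of any spanned $\cS$ and of $\cT/\cS$. If $\cT$ is a subcategory of the equivariant derived category, then any two markings of $\cS$ and $\cT/\cS$ come from a unique marking of $\cT$, called their lift.
\item Take a finite invariant stratification, in which the closure of each stratum is a union of strata. For each stratum, mark the category of objects supported on its closure, modulo those supported on its boundary. These markings have a unique lift for which every closed union of strata gives a spanned subcategory.
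\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cS_{<h}$ and $\cS_{>h}$ be generated by the marked objects of $\cS$ below and above the height $h$. Dividing first by $\cS_{<h}$ and then by the image of $\cS_{>h}$, we see that
\begin{equation}\label{cut}
\Hom(A,\cS_{<h})=0=\Hom(\cS_{>h},A')\ \Longrightarrow\ \Hom_\cT(A,A')=\Hom_{\cT/\cS}(A,A').
\end{equation}
This gives the induced markings and the uniqueness of lifts. To lift an object of height $h$, choose any preimage. By properness, only finitely many marked objects of $\cS$ have morphisms to or from it. So finitely many mutations make it left orthogonal to $\cS_{<h}$ and right orthogonal to $\cS_{>h}$. By \eqref{cut}, the resulting objects form a marking.

For (2), lift each stratum over its boundary, by induction. For two incomparable strata, semiorthogonality follows from \eqref{cut} applied to the intersection of their closures.
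\end{proof}

Now let $Z=G/P$ be a quotient of $F$, with its cells $S_y$. Suppose that each fibre of $\cX\to Z$ over a fixed point carries a continuous family of markings. Near $S_y$ the fibration is an equivariant product, and $\Hom(\cO_{S_y},\cO_{S_y}(n))$ is $0$ for $n<0$ and $\CC$ for $n=0$. Hence the objects $\cO_{S_y}\boxtimes A_w$ mark the stratum over $S_y$, and neighbours have the same morphisms as on the fibre. Lift these markings by Lemma \ref{lift}. Call a pair $(w,w')$ lying over $y<y'$ \emph{reversed} if $\Re w\ge\Re w'$.

\begin{lemma}\label{glue}
Let $\cR$ be either a $G$-invariant $Z$-linear admissible subcategory, or the subcategory supported on $D_\infty$.
\begin{enumerate}
\item If all the fibres $\cR_y$ are spanned, then so is $\cR$.
\item Suppose that every reversed pair admits such an $\cR$, with fibres spanned at all nearby configurations, that contains $A_{w'}$ but not $A_w$. Then the lifted markings form a continuous family.
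\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $D_\infty$, refine the stratification and use uniqueness. For admissible $\cR$, use induction on the cells, and form the lift $A$ of an object of height $h$ inside $\cR$. Let $A'$ be a marked object on the boundary, of height greater than $h$. The left adjoint projection of $A'$ to $\cR$ is supported on the boundary, and it is left orthogonal to the marked objects of $\cR$ there of height less than $h$. So it is generated by those of greater height, and $\Hom(A',A)=0$. The right adjoint gives the other orthogonality. Hence $A$ is also the lift in the whole category.

(2) Consider a crossing of two heights. Over a single $y$ the rule is inherited from the fibre. Over incomparable points the two objects are orthogonal. Over $y<y'$, uniqueness shows that $A_{w'}$ is mutated through $A_w$. This is the correct rule unless the pair is reversed. In that case $A_{w'}$ lies in $\cR$ both before and after the crossing, while $A_w$ does not. So the two objects are orthogonal, and the rule holds again.
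\end{proof}

Call an equivariant object $M$ \emph{connected} if $\Hom(M,M(n))$ is $0$ for $n<0$ and $\CC$ for $n=0$.

\begin{lemma}\label{conn}
Let $M$ be a connected object with proper support on a smooth Deligne--Mumford stack. If $M$ generates an admissible subcategory of the nonequivariant category, then $M$ is exceptional there.
\end{lemma}

\begin{proof}
The endomorphism dg algebra of $M$ is smooth and finite-dimensional. It is graded by weights $\ge0$, with $\CC$ in weight $0$. So the module $\CC$ has a finite minimal resolution. Let $n$ be the top weight of the algebra, and let $k\ge0$ be the top weight of a generator of this resolution. Then the resolution has cohomology in weight $n+k$, and so $n=0$.
\end{proof}

\subsection{A tube theorem}
The \emph{tube} over $\Omega\subset\RR^n$ is $\Omega+\ii\RR^n$.

\begin{lemma}\label{tube}
Let $\Delta\subset\CC^n$ be a $2\pi\ii\ZZ^n$-periodic analytic hypersurface, and fix a covering space of its complement. Let $\Omega_1,\Omega_2$ be convex open sets that meet. Then a section given over the tube of $\Omega_1\cup\Omega_2$, away from $\Delta$, extends uniquely to the tube of the convex hull, away from $\Delta$.
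\end{lemma}

\begin{proof}
Assume that $0\in\Omega_1\cap\Omega_2$. The tube over a star-shaped open set remains connected when $\Delta$ is removed. So extensions to such tubes are unique, and they glue. It therefore suffices to treat a neighbourhood of a triangle $\Theta=[0,b_1,b_2]$ with $b_i\in\Omega_i$, where the coordinates of $e=b_1-b_2$ are linearly independent over $\mathbb Q$. No complex line of direction $e$ lies in $\Delta$. Indeed, by periodicity and Kronecker's theorem, $\Delta$ would otherwise contain a translate of $\ii\RR^n$.

Suppose that the section exists near $s\Theta$ for all $s<s_0$. Let $\sigma$ lie over an interior point of $s_0[b_1,b_2]$. Choose a small polydisc $U\times U'$ about $\sigma$, with $U$ a disc of direction $e$, such that $\Delta$ misses $\partial U\times U'$. By the Zariski--van Kampen theorem, $\pi_1((U\times U')\setminus\Delta)$ is generated by loops in any general slice $U\times\{\mathrm{pt}\}$. The slices near the one through $s\sigma$, for $s$ slightly less than $s_0$, lie where the section exists. So the section extends over the polydisc. These local extensions agree, because they agree near the interior of $s_0\Theta$. By periodicity and compactness, the section extends beyond $s_0\Theta$.
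\end{proof}

\subsection{Rank one}\label{rankone}
Consider $\PP^1$ with $N$-th roots $D_0,D_\infty$ of its poles, where the coarse coordinate has tangent weight $\mu>0$ at $D_0$. Put $\cO_{i,j}=\cO(iD_0+jD_\infty)$. The equivariant group $\Hom(\cO_{i,j},\cO_{i',j'})$ is
\[
\CC\ \text{ if } i\le i',\ j\le j';\qquad \CC[-1]\ \text{ if } i>i',\ j>j';\qquad 0\ \text{ otherwise}.
\]
The equivariant category is the orthogonal sum of $\mu$ twists of the subcategory generated by the $\cO_{i,j}$.

Let $\Phi(u)=-ce^{Nu}-c'e^{-Nu}+\mu u+\cdots$, where the omitted terms are periodic and of lower order. The real part of $\Phi$ tends to $-\infty$ along the \emph{right valleys} $Nu-\tau\in2\pi\ii\, i+\RR_{>0}$ and the \emph{left valleys} $-Nu-\tau'\in2\pi\ii\, j+\RR_{>0}$. To an arc from the right valley $i$ to the left valley $j$ we attach $\cO_{i,j}$. To an arc between right valleys $i'<i$ we attach $\cO(iD_0)/\cO(i'D_0)$, and similarly on the left. This is the usual arc model of type $A$. Disjoint arcs are orthogonal, and two arcs with a common end have a single morphism, whose cone is their concatenation.

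The \emph{thimble} of a critical point is the arc through it lying over the horizontal ray that goes left from the critical value. The thimbles form an embedded tree joining all the valleys, and morphisms between them increase the height. So, together with their twists, they mark the configuration of critical values modulo $2\pi\ii$. By the Picard--Lefschetz formula these markings vary continuously.

The thimbles to the left of a regular level $\Re\Phi=b$ generate the same subcategory as the arcs in $\{\Re\Phi<b\}$. This subcategory is constant under deformations of $(\Phi,b)$ that keep the level regular, even if $\mu\ge0$ is allowed to be real. When $\mu=0$, the thimbles form a nonequivariant exceptional collection. Its members are restrictions of sheaves defined by the same formulas on $\cX$. Hence:

\begin{itemize}
\item[($*$)] A regular level that can be deformed to $\mu=0$ defines a $G$-invariant $F$-linear admissible subcategory of $D(\cX)$.
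\end{itemize}

We need one special case. Take $N=1$, and let $\cO(1)$ on $\PP^1$ have weights $\mu_+>\mu_-$. Put $\mu=\mu_+-\mu_-$ and
\[
\Phi=-e^u-e^{-t-u}+\mu u+\mu_+t .
\]
Its critical values $w^{\PP^1}(t)$ are primitives of $p\,dt$ on the curve $(p-\mu_+)(p-\mu_-)=e^{-t}$. Put $\ell(v)=v(\log v-1)$, with $\Im\log v\in\{0,-\pi\}$.
\begin{itemize}
\item As $\Re t\to+\infty$, the critical values are $\mu_\pm t+\ell(\pm\mu)+o(1)$, and the thimbles lift the structure sheaves of the two cells.
\item As $\Re t\to-\infty$, they are $\pm2e^{-t/2}+(\mu_++\mu_-)t/2+O(1)$. When $|\Re e^{-t/2}|$ is large, the left-hand thimble is a line bundle whose degree is independent of $\mu_\pm$.
\end{itemize}

\begin{lemma}\label{perturb}
Consider a holomorphic family of configurations that is uniformly close enough to $w^{\PP^1}(t)$ and may depend on further parameters. Suppose that near each branch point of the model the difference of the two values vanishes to order $3/2$ along a smooth hypersurface. Then the markings of the model extend to a continuous family of markings of these configurations.
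\end{lemma}

\begin{proof}
Transport the markings along straight segments. Outside small discs about the branch points, two nearby critical values have disjoint thimbles. This holds uniformly in $t$: at one end the values are far apart, and at the other end the Hessians are large. So the two objects are orthogonal, and every braid on them acts trivially. Inside the discs the two thimbles share one end, so there is a single morphism between them. The local monodromy is three half-twists, and this fixes such a pair.
\end{proof}

\subsection{Markings of the spectral cover}
We first describe the massive Toda system, with $q_j=e^{-t_j}$, in two regimes. For small $q$ its sheets correspond to the fixed points $y\in F$, and $\sum p_jdt_j$ has the primitives
\begin{equation}\label{T0}
w_y(t)=\langle t,p_y\rangle+\textstyle\sum_v\ell(v)+O(|q|),
\end{equation}
where $v$ runs over the tangent weights at $y$.

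Next fix $i\in I$. Let $F\to F_i$ be the corresponding $\PP^1$-bundle, put $n_j=-\langle\alpha_i,\alpha_j^\vee\rangle$, and suppose that $\varepsilon=\sum_{j\ne i}|q_j|(1+|q_i|)^{n_j/2}$ is small. Conjugate the Lax matrix by an element of $\exp(\CC e_i)$ so as to remove its component $h=\langle\alpha_i,p\rangle/2$. For $j\neq i$, this fixes $f_j$ and turns $e_j$ into a polynomial of degree $n_j$ in $h$. Up to $O(\varepsilon)$, the invariants then depend only on $h^2-q_i$ and $(p_j)_{j\ne i}$. They do so through the map from $\mathfrak t/s_i$ to the Weyl quotient of $\mathfrak t$, which is \'etale at the $p_y$.

By the implicit function theorem, the Toda system is therefore a union of simply branched double covers, one for each fixed point $y\in F_i$. On each of them, $p_j$ $(j\ne i)$ and $h^2-q_i$ are within $O(\varepsilon)$ of their values at $q=0$. The periods can be computed as $\varepsilon\to0$, and so they lie in $2\pi\ii\ZZ$. Integrating from this limit gives the primitive
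\begin{equation}\label{Ti}
w_y(t)=w^{\PP^1}(t_i)+\textstyle\sum_{j\ne i}t_j\langle\omega_j,p_y\rangle+\sum_v\ell(v)+O(\varepsilon),
\end{equation}
where $v$ now runs over the tangent weights of $F_i$ at $y$. It agrees with \eqref{T0} when $q_i$ is small. Note that $\mu_++\mu_-=\sum_{j\neq i} n_j\langle\omega_j,p_y\rangle$.

\begin{theorem}\label{global}
On the massive cover, $\theta$ has a primitive $w$ with values in $\CC/2\pi\ii\ZZ$. Outside a periodic hypersurface $\Delta\subset V$, the configurations of values of $w$ carry a continuous family of markings of $D^{\Gm}(\cX)$. Translation by $2\pi\ii\lambda$ acts on this family as $\otimes L_\lambda^{-1}$.
\end{theorem}

\begin{proof}
Choose constants $N\ll C\ll C'\ll C''$. Consider the unit neighbourhoods of the following sets of real parameters, where $s\ge0$ and $\eta$ is dominant:
\begin{gather*}
\Omega_1:\ (C\rho+\eta,-s,-s),\qquad \Omega_2:\ (C\rho+\eta,0,s),\qquad \Omega_3:\ ((C+\kappa s)\rho+\eta,s,0),\\
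\Omega_{4,i}:\ \bigl(C\rho+C'(\rho-\omega_i)-s\alpha_i,\ -C''-3s,\ -C''-3s\bigr)\qquad(i\in I).
\end{gather*}
Each is convex and meets $\Omega_1$. The directions of these rays generate a cone containing the vector $(-(1-3\kappa\sum a_i)\rho,0,0)$, the dominant weights, and vectors whose last two coordinates are $(-1,-1)$, $(0,1)$ and $(1,0)$. By \eqref{kappa}, the convex hull is therefore the whole space.

So it suffices to construct $w$ and the markings, compatibly, over these tubes. Indeed, Lemma \ref{tube} first extends $w$ over the complement of the branch locus. Since $\theta$ is locally bounded, so is $e^w$. Hence the branch locus and the collisions together form an analytic hypersurface $\Delta$. Lemma \ref{tube} then extends the markings. The translation property is visible in the construction, and it persists by uniqueness.

\smallskip\noindent\textbf{Step 1: $\Omega_1,\Omega_2,\Omega_3$.}
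Here the solutions are the critical points of
\[
\Phi_y(u)=g(u)+w_y(t-uH),
\]
with $w_y$ as in \eqref{T0}. We let $w$ be the critical values. The error term in \eqref{T0} is small on a left half-plane reaching well beyond all the critical points. We cut it off where $ce^{Nu}$ dominates. This creates no critical points and does not affect the lifting of rays. So \S\ref{rankone}, with $\mu=m_y$, marks the fibres of $\cX\to F$.

We apply Lemma \ref{glue}. For $y<y'$ we have $\Re\langle t,p_{y'}-p_y\rangle\ge\min_j\Re t_j$, so reversed pairs occur only for large $s$. Apart from the term $\Re\langle t,p_y\rangle$, the real parts of the critical values are as follows, up to $O(1)$.

On $\Omega_1$ they are $\pm\Re\zeta$, where $\zeta=2\sqrt{cc'}$. For a reversed pair, $|\Re\zeta|$ is large, $w'$ lies in the left group and $w$ in the right group. We use ($*$) with the level between the two groups.

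On $\Omega_2$ they are $0$ and $-m_ys/N$, each $N$ times. The second group spans the objects supported on $D_\infty$. Since $m_y\ge m_{y'}$, a reversed pair has $w'$ in the second group and $w$ in the first. We use the subcategory supported on $D_\infty$.

On $\Omega_3$, with $\mu$ in place of $m_y$, there are $N+1$ values $0$ and $N-1$ values $b_k+\mu s/(N-1)$, where the $b_k$ do not depend on $\mu$. Put $b_k=0$ for the first group. The numbers $b_k$ of a reversed pair differ by at least $C+3\kappa s/4-O(1)$. So between them there is a number $b$ far from every $b_k$ and from the interval $[-\kappa s/4,0]$. The level $b+\mu s/(N-1)$ is regular for $0\le\mu\le\max m_y$, and ($*$) applies.

\smallskip\noindent\textbf{Step 2: $\Omega_{4,i}$.}
The critical points $u_k$ of $g$ have bounded real part. They form two groups, with values $\pm\zeta+O(1)$ modulo $2\pi\ii$. Here $|\zeta|\asymp e^{C''+3s}$, whereas $p=O(e^s)$. So the solutions have $u=u_k+O(e^s/|\zeta|)$, and we define
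\[
w=g(u)+w_y(t-uH)=g(u_k)+w_y(t-u_kH)+O(e^{2s}/|\zeta|),
\]
with $w_y$ as in \eqref{Ti}. For each $k$ and $y$, the double cover is still simply branched. Since $dw=\theta$, the difference of the two values vanishes to order $3/2$ along the branch locus. So Lemma \ref{perturb} marks the fibre of $F\to F_i$ over $y$.

Let $\cR_n$ be generated by the $D(F)\otimes\cO_{l,n-l}$, $l\in\ZZ$. It is an orthogonal sum of $N$ copies of $D(F)$, and $D(\cX)=\langle\cR_n,\cR_{n+1}\rangle$. Two zones cover all arguments of $\zeta$.
\begin{itemize}
\item If $|\Im\zeta|\ge|\zeta|/2$, the thimbles $M_k$ of $g$ in the lower and upper groups are the generating line bundles of some $\cR_n$ and $\cR_{n+1}$.
\item If $|\Re\zeta|\ge|\zeta|/4$, those in the left group are the generating line bundles of some $\cR_n$, and the others become the generating line bundles of the quotient by $\cR_n$.
\end{itemize}
On the fibre of $\cX\to F_i$ over $y$, tensor the markings of $\PP^1$ with the $M_k$, and lift over $\cR_n$ by Lemma \ref{lift}.

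In the second zone the two groups have separated real parts, so the lift is continuous. In the first zone, translate so that $\Im\sigma$ is bounded. Then only finitely many objects occur up to twist, and their heights are $\pm\Im\zeta+O(e^s)$. So the lift requires no mutation, and objects of different groups are orthogonal whenever their heights cross. The markings are thus continuous there, and they agree on the overlap of the two zones.

Now apply Lemma \ref{glue} over $F_i$. By \eqref{Ti}, the base contributes at least $C'-O(C)$ to the difference of real parts over $y<y'$. For a reversed pair we choose $\cR$ as follows.
\begin{itemize}
\item If the two points are in different groups, take the subcategory of the group of $w'$.
\item If they are in different copies of $D(F)$ in one group, take the copy of $w'$.
\item If they are in one copy, then $|\Re q_i^{1/2}|$ is large. Take the twist of $D(F_i)$ by the left-hand thimble.
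\end{itemize}
When the chosen subcategory lies in the quotient by $\cR_n$, we take its preimage.

It remains to compare the two steps on $\Omega_1\cap\Omega_{4,i}$. By Lemma \ref{glue}(1), the marking of Step 1 spans $\cR_n$. On each copy of $D(\PP^1)$ it induces the lift of the structure sheaves of the two cells, which is the marking of the model. By uniqueness of lifts, the two constructions agree.
\end{proof}

\subsection{The massless limit}

\begin{proposition}\label{stokes}
Suppose that the spectrum at $\sigma$ is simple, with distinct real parts. Then $D(\cX)$ has a full exceptional collection indexed by the spectrum from left to right, with the following properties.
\begin{enumerate}
\item For $a\gg0$, its first $k$ objects generate the subcategory spanned by the $k$ leftmost cosets of the marking at $a\cdot\sigma$.
\item As $\sigma$ moves through simple spectra, the collection is mutated by the braid traced out by the spectrum. A full counterclockwise turn acts as the inverse Serre functor.
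\item Translation by $2\pi\ii\lambda$ acts as $\otimes L_\lambda^{-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
After rescaling, the massive solutions at $a\cdot\sigma$ are holomorphic in $1/a$. Integrating $\theta$ gives
\[
w_k=az_k+b_k\log a+h_k(1/a),
\]
with $h_k$ holomorphic. So for $a\gg0$ the real parts define a flag of spanned subcategories, and this flag is locally constant in $\sigma$.

Let $\arg a$ increase from $0$ to $\pi$. Each pair of points has one wall $\Re w_k=\Re w_l$. The walls are definable in the o-minimal structure $\RR_{\mathrm{an},\exp}$, so for large $|a|$ they are arcs that either coincide or are disjoint. The flag is constant between walls.

On a wall, take a maximal group of cosets with equal real parts, and let $A_1,\dots,A_n$ mark the corresponding subquotient. Number them so that $\Im(az_k)$ increases. The flags on the two sides of the wall are spanned by these objects in the two opposite orders. Each $A_k$ is determined by its membership in a step of one flag and its image in a graded piece of the other. So it is constant along the wall. For $k>l$ we have $\Im(w_k-w_l)\to+\infty$ along the wall. Hence $\Hom(A_k(j),A_l)=0$ for \emph{all} $j$.

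The half-turn is thus a sequence of transpositions in the flag, one for each pair. At each of them, the generator that moves left is left orthogonal to the other one, in their two-step subquotient.

We claim that any such sequence comes from an SOD. Let $\cS$ be the penultimate step of the initial flag, and follow the last index as it moves to the left. Let $\cK\subset\cS$ be the step just before this index, and let $A$ be its generator modulo $\cK$. At the start $\cK=\cS$. A transposition involving this index replaces $A$ by a lift that is left orthogonal to the piece removed from $\cK$. The other transpositions change neither $\cK$ nor $A$. So $A$ is always left orthogonal to $\cS/\cK$. At the end $\cK=0$, and we obtain an SOD of the whole category into $\cS$ and $\langle A(j)\rangle_{j}$. The flags induce a sequence of the same kind on the quotient by the $A(j)$, which is equivalent to $\cS$. The claim follows by induction.

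The resulting SOD is stable under $(1)$, so it gives an SOD of $D(\cX)$. Each component is generated by a connected object, which is exceptional by Lemma \ref{conn}. The transpositions are then mutations, and two half-turns give the inverse Serre functor. Any path of simple spectra is homotopic to a composite of rotations and of paths along which the real parts stay distinct. This proves (2). Part (3) follows from Theorem \ref{global}.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Blocks near the boundary}
Let $\sigma_K$ be a $K$-point, and let $Z_K$ be the flag variety whose Levi subgroup has nodes $K$. For general $\sigma$ near $\sigma_K$, the spectrum falls into \emph{clusters} about the distinct values of $z$ at $\sigma_K$. After a rotation we may assume that these values have distinct real parts and distinct imaginary parts. Proposition \ref{stokes} then gives an SOD with one \emph{block} for each cluster.

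\begin{lemma}\label{block}
\begin{enumerate}
\item The blocks are stable under $\cO(D_\infty)$ and under $L_{\omega_j}$ for $j\notin K$. So they are linear over the contraction defined by these classes, and they restrict to $\cX^\circ$ and to the fibres of $\cX^\circ\to Z_K$.
\item At a general $I$-point, the exceptional object of a solution with $x\ne0$ is supported on $D_0$.
\item Let $U\subset\cX^\circ$ be the preimage of the open cell of $Z_K$. If a cluster contains exactly one top solution, then the restriction of its block to $U$ is generated by a connected object.
\end{enumerate}
\end{lemma}

\begin{proof}
Small loops about $c'=0$ and $Q_j=0$ keep the clusters apart. So Proposition \ref{stokes}(3) gives (1). In (2), the object is invariant under $\cO(D_\infty)$. Its support therefore has finite image in the projective cone over $R$. This image is invariant under $G$ and under scaling, so it is the vertex.

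For (3), scale the parameters $(Q_j)_{j\in K}$ and $c$ of $\sigma_K$ by a real number $a\gg0$, and set $t_j=\tau'=T$ for $j\notin K$. Then $\partial_Tw=\sum_{j\notin K}p_j+\xi$. At $T=\infty$ these $p_j$ are the coordinates of some $p_y$, and $\xi$ is $0$ or some $-m_{y'}/N$. So $\partial_Tw$ has a real limit $\nu$. Call a massive solution \emph{top} if $\nu$ is maximal. These are the solutions with $\xi=0$ that belong to the open cell, and as $a\to\infty$ they degenerate to the top solutions of $\sigma_K$.

The roots of a monic polynomial are H\"older continuous in its coefficients. Applying this to $p_j$, $\xi$ and $z$, we obtain
\begin{equation}\label{est}
w=w^\infty(a)+\nu T+O(a^{b}e^{-T/b}),\qquad dw^\infty/da\to z,
\end{equation}
where $b$ is a constant and $z$ is the centre of the cluster. For small $\delta>0$, the same estimates show that the clusters keep separated real parts when we increase the real parts of $t_j$ and $\tau'$ from $a\cdot\sigma$ to $T=\delta a$. So the flag of blocks is spanned at $T=\delta a$.

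On $\Omega_2$, for $T$ large, Lemma \ref{glue}(1) shows that the non-top solutions span the subcategory $\cS$ of objects supported off $U$. If $T$ is large enough, the top solutions stay rightmost while the other parameters move to their present values. So the non-top solutions still span $\cS$.

Now decrease $T$ to $\delta a$. Choose $a$ so that, for different clusters, the numbers $\Im w^\infty$ stay a fixed distance apart modulo $2\pi$. By \eqref{est} such $a$ can be taken arbitrarily large, and then heights from different clusters do not cross. Within a cluster the values $w^\infty$ differ by $o(a)$, so the top solutions stay to the right of the others. Hence $\cS$ is also spanned at $T=\delta a$. By Lemma \ref{lift}, the restriction of our block to $U$ is marked by a single coset.
\end{proof}

\begin{lemma}\label{rigid}
Let $Y$ be the blowing-up of $\CC^r$ at the origin, or the stack $[\CC/\mu_r]$, with $r\ge2$. Let $E_0$ be the exceptional or root divisor. Let $A$ be an exceptional object supported on $E_0$, with $\Hom(A,A(iE_0))=0$ for $1\le i\le r-2$. Then $A$ is a line bundle on $E_0$, up to shift.
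\end{lemma}

\begin{proof}
Put $M=A^\vee\otimes A$. Since $K_Y=(r-1)E_0$, the groups $H^\bullet(M(iE_0))$ for $i=0,\dots,r-1$ are $\CC,0,\dots,0,\CC[-\dim Y]$. The bundle $\bigoplus_{i=0}^{r-1}\cO(-iE_0)$ is tilting. So $M$ is an extension of two shifted simple modules, namely $\cO_{E_0}$ and $\cO_{E_0}(E_0)[-1]$. The derived fibres of $M$ have dimension at most $4$, and so those of $A$ have dimension at most $2$. Thus $A$ is a shifted line bundle on a divisor. That divisor is $E_0$, because $\mathcal H^0(M)=\cO_{E_0}$.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
We switch on the parameters in stages, each much smaller than the preceding ones, and keep $c'$ smallest of all. The clusters then refine one another.

\smallskip\noindent\textbf{Step 1: removing the root.}
Take $K=\emptyset$. There is a central cluster at $0$. There are also $N-1$ outer clusters, given by $x^{N-1}=-1/(Nc)$, and each of them has one top solution. By Lemma \ref{block}, an outer block is supported on $D_0$, and over the open cell of $F$ it is generated by a connected object. The cell has positive weights, so the restriction of this object to the fibre $[\CC/\mu_N]$ over the fixed point is connected. By Lemma \ref{conn} it is exceptional.

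The translation $\tau\mapsto\tau+2\pi\ii$ turns the outer clusters counterclockwise by one step, and it acts as $\otimes\cO(-D_0)$. Join the outer clusters to a base point by radial segments followed by arcs of a large circle. These paths are rotations of one another. So by Proposition \ref{stokes}(2), the outer blocks become, after mutations,
\[
\mathcal A,\ \mathcal A(-D_0),\ \dots,\ \mathcal A(-(N-2)D_0).
\]
By Lemma \ref{rigid} and $G$-invariance, every fibre of $\mathcal A$ is generated by the same $\cO_{D_0}(kD_0)$. Hence $\mathcal A=D(F)\otimes\cO_{D_0}(kD_0)$, and we have found the standard SOD of a root stack, up to twist. The central block, restricted to $\cX^\circ$, is therefore $D(\Tot_F(L_H^{-1}))$.

\smallskip\noindent\textbf{Step 2: removing the flags.}
Take $K=J$. The central cluster splits according to the values $z_*$. Fix one of them. Its block is linear over $X^\circ$. By Lemmas \ref{spec}(2) and \ref{block}(3), it is generated by a connected object $M$ over the open cell of $X^\circ$. This cell is an affine space with positive weights, and $\Tot_F(L_H^{-1})\to X^\circ$ is smooth and proper. So Lemma \ref{conn} shows that $M$ is exceptional on the fibre over the origin. By the graded Nakayama lemma, it is relatively exceptional over the whole cell.

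The $G$-translates of the cell cover $X^\circ$, and $X^\circ$ has trivial Brauer group. Hence the block of $z_*$ is $X^\circ$-linearly equivalent to $D(X^\circ)$. From now on we work inside this block.

\smallskip\noindent\textbf{Step 3: the two blowings-up.}
Take $K=J\cup\{\gamma'\}$, so that $Z_K=Z_\gamma$. By Lemma \ref{spec}(3), the cluster of $z_*$ splits into a central cluster and $r_\gamma-1$ outer ones, each with one top solution. A loop about $Q_{\gamma'}=0$ turns the outer clusters by one step. It acts by $L_{\omega_{\gamma'}}$, which equals $\cO(-R)$ on the fibres of $X^\circ\to Z_\gamma$. These fibres are blowings-up of $\CC^{r_\gamma}$. The argument of Step 1 now shows that, after mutations, the outer blocks are the components of $\cJ_\gamma$. The central block is therefore equivalent to $D(X_\gamma^\circ)$.

\smallskip\noindent\textbf{Step 4: comparing the two decompositions.}
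For small general $(Q_\alpha,Q_\beta)$, Lemmas \ref{spec}(2) and \ref{block}(2) give an SOD of $D(X^\circ)$. It has one block $\mathcal C$ for the solutions with $x=0$. Its other components are exceptional objects supported on $R$.

In the region of Step 3 with $\gamma=\beta$, none of these exceptional objects lies in the central block. Indeed, let $A\ne0$ have proper support on $X^\circ_\beta$. By \eqref{K}, some canonical section gives a nonzero map $A\to A\otimes K$. By Serre duality $\operatorname{Ext}^{\dim X^\circ}(A,A)\neq0$, so $A$ is not exceptional. Hence in this region the exceptional objects refine $\cJ_\beta$.

Join this region to the region with $\gamma=\alpha$ by a path of general parameters. Along the path the SOD changes by mutations. Carry the objects on the right of $\mathcal C$ to the far left by the Serre functor. Then these mutations become moves. At the end of the path, after further moves, an initial segment generates $\cJ_\alpha$. \qed

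\subsection{From the local model to the flip}

\begin{proof}[Proof of Theorem \ref{main}]
By the classification in \cite{LX}, no nontrivial diagram automorphism fixes both marked nodes. So $E\to B$ is associated with a torsor under the adjoint group of $G$. The exceptional collections on $Z_\beta$ in Theorem \ref{local} are $G$-invariant. They therefore descend to $B$-linear SODs of the centre in $Y_\beta$, with components $D(B,\mathfrak a_i)$ \cite{El}. This refines Orlov's decomposition for $X\to Y_\beta$.

Let $\mathcal N\to\mathbb A^1$ be the deformation of $X$ to the normal bundle of $E$. Orlov's components and their refinements are defined in this family, by kernels supported over $E\times\mathbb A^1$. Apply the moves of Theorem \ref{local} to them. Moves are given by convolutions, relative duals and cones of kernels, so they commute with restriction to the fibres over $\mathbb A^1$.

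The fibre over $0$ is a bundle over $B$ with fibre $X^\circ$, and there the moves also commute with restriction to the points of $B$. So over $0$ the resulting initial segment equals a twist of Orlov's subcategory for $X\to Y_\alpha$. This equality is the vanishing of certain cones of adjunction maps, whose supports are proper over $\mathbb A^1$. It therefore holds on a general fibre, which is $X$.

The orthogonal complement of the segment is $D(Y_\alpha)$. It consists of the remaining components $D(B,\mathfrak a_i)$ and a copy of $D(Y_\beta)$. Since $\cJ_\gamma$ has length $\chi(R)(1-1/r_\gamma)$, the number of remaining components is $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{zero}]
The section $s$ is a function on $X^\circ$, and a fibrewise linear function on each $X_\gamma^\circ$. By Isik's theorem \cite{Is}, $D(V_\gamma)$ is the singularity category of $\{s=0\}\subset X^\circ_\gamma$, taken equivariantly for fibrewise scaling. The embedding $D(X_\beta^\circ)\to D(X_\alpha^\circ)$ given by Theorem \ref{local} is a composite of pullback, twists, mutations and pushforward. It and its adjoints are equivariant for scaling and linear over $\CC[s]$. By base change \cite{Ku}, they induce adjoint functors on the zero fibres, which preserve bounded complexes and perfect complexes. The unit remains an isomorphism, so the induced functor on singularity categories is fully faithful.
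\end{proof}

\end{document}
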